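\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cS{\mathcal{S}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\title[Weak uniqueness]{Weak uniqueness for diffusions with piecewise continuous and variably conical coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weak uniqueness is established for uniformly nondegenerate It\^o equations whose diffusion matrix, in small balls around each point, is close to a layered or to a conical matrix that may change from ball to ball. It follows that the theorem of Bass and Pardoux on piecewise constant coefficients remains true for piecewise continuous ones, even if the pieces are bounded by arbitrarily intersecting $C^1$, convex, or analytic hypersurfaces.
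\end{abstract}

\maketitle

\section{Introduction and main result}

The subject of this article is uniqueness in law (weak uniqueness) for It\^o's equation
\begin{equation}\label{sde}
dX_t=\sqrt{2a(X_t)}\,dW_t+b(X_t)\,dt,\qquad X_0=x_0,
\end{equation}
in $\bR^d$, $d\ge2$. The coefficients are bounded and Borel, and the symmetric matrix $a$ is uniformly positive definite. With \eqref{sde} we associate the operator
$$
Lu(x)=a^{ij}(x)D_{ij}u(x).
$$

Weak solutions always exist \cite{Kr80}. Their law is unique if $d=2$ or if $a$ is continuous \cite{SV}, and it need not be unique if $d\ge3$ \cite{Na,Sa99}. Bass and Pardoux \cite{BP} proved uniqueness when $\bR^d$ is split into finitely many polyhedra and $a$ is \emph{constant} in each of them. Their proof relies on exact invariance under dilations and under translations along the faces.

Our main purpose is to replace ``constant'' with ``continuous''. To the best of our knowledge, this has been open since \cite{BP}, even for coefficients that are smooth up to the boundary of each polyhedron. We also allow curved pieces with edges and cusps of every dimension.

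Two other approaches to discontinuous coefficients are known. The first goes through solvability in $W^2_p$ with $p\ge d$. It covers VMO coefficients \cite{CFL} and jumps across a hyperplane (see \cite{Ga,KK}). In \cite{Kr09} Krylov carried it to coefficients that, in each small ball, are close to a function of one curvilinear coordinate chosen for that ball. This approach breaks down where several interfaces meet. Dong and Kim \cite{DK} showed that for $p\ne2$ the $W^2_p$ estimate can fail for coefficients that are constant in each quadrant of the plane, and for coefficients measurable in two variables one only has $p$ close to $2$ \cite{DKr}. A survey is given in \cite{Do}. The second approach removes small exceptional sets. After the work of Cerutti, Escauriaza, and Fabes \cite{CEF} and of Krylov \cite{Kr92}, Safonov \cite{Sa94} proved uniqueness when the closure of the set of discontinuities is countable or has sufficiently small Hausdorff dimension. Some cases of discontinuities on a cone or a line are treated in \cite{Kr04}.

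We borrow our scheme from \cite{Kr09}. There a model operator is chosen separately in each ball, direct estimates are obtained by differentiating only along the directions in which the model is constant, and the local information is assembled without relating the choices made in different balls. Here the model may be constant along a subspace $V$ of any dimension. If $V$ has codimension at most one, a stopping time argument in the spirit of Section 2 of \cite{Kr09} still controls second derivatives. In higher codimension such control is lost, and we compare two rates of decay instead. At a point of $V$, the oscillation of any solution decays strictly faster than a positive solution in the complement of $V$ can. Hence the difference of two solutions cannot attain a positive maximum there. For $V$ a point, this comparison goes back to \cite{CEF,Kr92,Sa94}. The passage from the model to the actual operator follows Caffarelli \cite{Ca}, and the induction on $\dim V$ resembles both \cite{BP} and Federer's dimension reduction.

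We only treat time-independent coefficients. General Lipschitz interfaces, general BV coefficients, and the uncountable exceptional sets of \cite{Sa94} are not covered.

Fix $\delta\in(0,1)$. Let $\bS_\delta$ be the set of symmetric $d\times d$ matrices with eigenvalues in $[\delta,\delta^{-1}]$, and let $\cA$ be the set of Borel $\bS_\delta$-valued functions on $\bR^d$. Functions equal almost everywhere are identified. By $B_r(x)$ we denote open balls, and $B_r=B_r(0)$.

\begin{assumption}\label{A1}
We have $a\in\cA$, and $b$ is bounded and Borel.
\end{assumption}

There are two kinds of models. Call $\bar a\in\cA$ \emph{layered} if $\bar a(x)=\hat a(\psi^1(x))$, where $\hat a:\bR\to\bS_\delta$ is Borel and $\psi$ is a $C^2$ diffeomorphism of $\bR^d$ such that all first and second order partial derivatives of the components of $\psi$ and $\psi^{-1}$ are bounded by $\delta^{-1}$. Set
$$
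\omega(x,r)=\inf\Big\{\fint_{B_r(x)}|a-\bar a|\,dx':\ \bar a\text{ is layered}\Big\}.
$$
Call $\bar a\in\cA$ a \emph{cone} if $\bar a(t\,\cdot)=\bar a$ for all $t>0$. Its \emph{spine} is the linear subspace $\{\xi:\bar a(\cdot+\xi)=\bar a\}$. A cone is \emph{proper} if its spine has codimension at least two. All other cones are layered.

For a bounded Borel function $h$ write $h_{x,r}=h(x+r\,\cdot)$. If $h_{x,r}$ converges in $L_{1,\rm loc}$ as $r\downarrow0$, the limit $T_xh$ is the \emph{tangent} of $h$ at $x$. We say that $h$ is \emph{tame} if the iterated tangents $T_{x_n}\cdots T_{x_1}h$ exist for all $n$ and all $x_1,\dots,x_n$.

\begin{assumption}[$\gamma$]\label{A2}
At each point $x$ outside a countable set, one of the following holds:

(i) $\limsup_{r\downarrow0}\omega(x,r)<\gamma$;

(ii) every sequence $r_n\downarrow0$ has a subsequence along which $a_{x,r_n}$ converges in $L_{1,\rm loc}$ to a proper tame cone.
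\end{assumption}

\begin{remark}\label{R1}
Condition (i) is the hypothesis of \cite{Kr09}, with no uniformity in $x$ required. In (ii) the cone and its spine may depend on the subsequence, so that the model again varies with the ball. If $a$ is tame, then $T_xa$ is a tame cone for each $x$. Thus (ii) holds at $x$ if $T_xa$ is proper, and (i) holds with any $\gamma>0$ otherwise.
\end{remark}

\begin{theorem}\label{T}
There is a constant $\gamma=\gamma(d,\delta)>0$ such that, under Assumptions \ref{A1} and \ref{A2} $(\gamma)$, weak uniqueness holds for \eqref{sde} for every $x_0\in\bR^d$.

Moreover, let $B$ be a ball, $f\in L_d(B)$, $g\in C(\partial B)$, and let smooth $a_n\in\cA$ converge to $a$ in $L_1(B)$. Then the solutions $u_n\in W^2_{d,\rm loc}(B)\cap C(\bar B)$ of $a_n^{ij}D_{ij}u_n=f$ in $B$, $u_n=g$ on $\partial B$, converge uniformly to a limit independent of the choice of $a_n$.
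\end{theorem}

Call a set \emph{elementary} if it is an open set of class $C^1$, an open convex set, or a set $\{g>0\}$ with $g$ real analytic in $\bR^d$.

\begin{corollary}\label{C}
Under Assumption \ref{A1}, the conclusions of Theorem \ref{T} hold in each of the following cases.

(a) Up to a null set, $\bR^d$ is a locally finite union of disjoint sets $D_i$. Each $D_i$ is built from elementary sets by finitely many unions, intersections, and complements, and $a|_{D_i}$ extends continuously to $\bar D_i$.

(b) All points outside a countable set are Lebesgue points of $a$. In particular, this is so if $a$ has countably many discontinuities, which may be dense.
\end{corollary}

Both statements are proved in Section \ref{S5}. Section \ref{S2} contains general facts that reduce the problem to a local one. Layered models are dealt with in Section \ref{S3}, and conical ones in Section \ref{S4}.

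We close this section with examples. The first is the rank-based system
$$
dX^i_t=\sigma_{k(i,X_t)}(X_t)\,dW^i_t+b^i(X_t)\,dt,\qquad i=1,\dots,d,
$$
where $k(i,x)$ is the rank of $x^i$ among $x^1,\dots,x^d$. The theorem of \cite{BP} gives weak uniqueness for constant $\sigma_k>0$. Corollary \ref{C} gives it for all continuous $\sigma_k$ lying between two positive constants, whether or not multiple collisions occur.

Next let $d=3$, use cylindrical coordinates $(y,r,\vartheta)$, and set
$$
Lu=u_{yy}+u_{rr}+c(x)\,(r^{-1}u_r+r^{-2}u_{\vartheta\vartheta}),
$$
where $c$ is continuous and lies between two positive constants. These coefficients are tame. For $c\equiv1/6$ the functions $r^{5/6}$ and $r^{4/3}\cos2\vartheta$ are annihilated by $L$ off the axis. The first reflects the fact that the diffusion hits the axis, and the second is not in $W^2_3$ near the axis. So one can neither ignore the axis nor work in $W^2_d$.

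Finally, let $a$ take three distinct values according to the third of the circle in which the angle $\vartheta+\ln\ln(3+1/r)$ lies. At points of the axis $a$ has no tangent, but Assumption \ref{A2} (ii) holds there, with a cone that keeps turning as the ball shrinks. At all other points (i) holds.

\section{Generalized solutions and regular points}\label{S2}

Unless stated otherwise, $N$ denotes constants depending only on $d$ and $\delta$. Given $a_n$ or $\bar a$, we write $L_n$ or $\bar L$ for the corresponding operator. The following notion is that of a good solution from \cite{CEF}. For its relation to viscosity solutions, which we do not use, see \cite{Je}.

\begin{definition}
For a ball $B$ and $f\in L_d(B)$, let $\cS(B,f)$ be the set of $u\in C(\bar B)$ for which there are $\bS_\delta$-valued $a_n\in C^\infty(\bar B)$ and $u_n\in C^\infty(\bar B)$ such that
$$
a_n\to a\ \text{ in }L_1(B),\qquad u_n\to u\ \text{ in }C(\bar B),\qquad L_nu_n\to f\ \text{ in }L_d(B).
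$$
We say that $u$ \emph{solves} $Lu=f$ in an open set $G$ if $u\in\cS(B,f)$ for every ball $B\Subset G$.
\end{definition}

An element of $\cS(B,f)$ solves $Lu=f$ in $B$. Note that the difference of two solutions need not be a solution.

\begin{lemma}\label{basic}
(a) If $u$ solves $Lu=f$ and $h\in C^2$, then $u+h$ solves $L(u+h)=f+Lh$.

(b) Solutions satisfy Aleksandrov's estimate
$$
\max_{\bar B_r}u\le\max_{\partial B_r}u+Nr\|f^-\|_{L_d(B_r)}
$$
and the interior H\"older estimate of Krylov and Safonov. Nonnegative solutions in $B_{2r}$ satisfy Harnack's inequality
$$
\sup_{B_r}u\le N\big(\inf_{B_r}u+r^2\sup_{B_{2r}}|f|\big).
$$

(c) If $u$ solves $Lu=f$ in $G$ and $f\ge c>0$, then $u$ has no local maximum in $G$.

(d) Let $a_n\in\cA$, and let $u_n$ solve $L_nu_n=f_n$ in open sets that eventually contain any compact subset of $G$. If $a_n\to a$ in $L_1$, $f_n\to f$ in $L_d$, and $u_n\to u$ uniformly, all locally in $G$, then $u$ solves $Lu=f$ in $G$.

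(e) Let $a_n,f_n,g_n$ be smooth, with $a_n$ taking values in $\bS_\delta$, $f_n$ bounded in $L_d(B)$, and $g_n$ convergent in $C(\partial B)$. Then the solutions of $L_nu_n=f_n$ in $B$, $u_n=g_n$ on $\partial B$, form a precompact set in $C(\bar B)$.
\end{lemma}

\begin{proof}
Assertion (a) follows from the definition, and (d) follows by a diagonal argument. For smooth solutions, (b) and (e) can be found in Chapter 9 of \cite{GT}, and the estimates in (b) pass to the limit. If $x_0$ is a point of local maximum in (c), then for small $\varepsilon>0$ the function $u-\varepsilon|x-x_0|^2$ has a strict local maximum and a nonnegative right-hand side. This contradicts Aleksandrov's estimate.
\end{proof}

We also need an estimate that originates with Evans \cite{Ev} and Lin \cite{Li}. In the form below it is Lemma 7.8 of \cite{CC}, after scaling and covering.

\begin{lemma}\label{Lin}
There is a $\beta=\beta(d,\delta)>0$ with the following property. Let $w\in C^2(\bar B_2)$, let $Lw\le h$ with a continuous $h\ge0$, and let $t>0$. Then, for all $x\in B_1$ outside a set of measure at most
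$$
Nt^{-\beta}\big(\sup_{B_2}|w|+\|h\|_{L_d(B_2)}\big)^\beta,
$$
we have $w(x')\ge w(x)+Dw(x)\cdot(x'-x)-t|x'-x|^2$ for all $x'\in B_2$.
\end{lemma}

\begin{definition}
\emph{Uniqueness holds in a ball} $B$ if, for each $f\in L_d(B)$, any two elements of $\cS(B,f)$ that agree on $\partial B$ coincide. A point is \emph{regular} (for $a$) if it has a neighborhood $G$ such that uniqueness holds in every ball $B\Subset G$. The closed set of irregular points is denoted by $\Gamma$.
\end{definition}

\begin{lemma}\label{reg}
(a) To verify uniqueness in $B$, it suffices to consider $f\in C^\infty(\bar B)$.

(b) If $G$ is open and $G\cap\Gamma=\emptyset$, then uniqueness holds in every ball $B\Subset G$. Furthermore, a linear combination of solutions in $G$ is a solution, with the corresponding combination of the right-hand sides.
\end{lemma}

\begin{proof}
(a) Let $u\in\cS(B,f)$ have approximations $a_n,u_n$, and let $f'$ be smooth. Solve $L_nu_n'=f'$ with $u_n'=u_n$ on $\partial B$. A subsequence converges to some $u'\in\cS(B,f')$ with the boundary values of $u$, and $|u-u'|\le N(B)\|f-f'\|_{L_d(B)}$. If $u'$ is determined by $f'$ and the boundary values, then letting $f'\to f$ shows that $u$ is determined as well.

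(b) Suppose that uniqueness holds in $B$, and let $u\in\cS(B,f)$, $v\in\cS(B,g)$. Take the matrices $a_n$ used for $u$, and solve $L_nv_n=g_n$, where the smooth right-hand sides and boundary values approximate those of $v$. By Lemma \ref{basic} (e) and uniqueness, $v_n\to v$. Hence $u+v\in\cS(B,f+g)$.

Now let $B\Subset G$, and let $u,v\in\cS(B,f)$ agree on $\partial B$. By what was just shown, $u-v$ solves the homogeneous equation near each point of $B$. By Harnack's inequality, the set on which it attains a positive maximum would be open, which is impossible. So $u\le v$, and by symmetry $u=v$. Both assertions follow.
\end{proof}

The link between generalized solutions and \eqref{sde} is known (cf.\ \cite{Kr92}). We prove the implication that we need, using the familiar device of mollifying the Green's density.

\begin{theorem}\label{prob}
If $\Gamma=\emptyset$, then weak uniqueness holds for \eqref{sde} for every $x_0$.
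\end{theorem}

\begin{proof}
By Girsanov's theorem we may assume that $b=0$. Fix a solution $X$ and a $\lambda>0$. By Krylov's estimate (Chapter 2 of \cite{Kr80}), there is a function $\mu\ge0$ such that
$$
E\int_0^\infty e^{-\lambda t}f(X_t)\,dt=\int f\mu\,dx
$$
for all bounded Borel $f$. Let $\zeta_n$ be the Gaussian density with covariance $I/n$. Put $\mu_n=\mu*\zeta_n$ and $a_n=((a\mu)*\zeta_n)/\mu_n$. Then $a_n$ is smooth and $\bS_\delta$-valued, and $a_n\to a$ almost everywhere on $\{\mu>0\}$. For $\varphi\in C^2_0$, It\^o's formula applied to $\varphi*\zeta_n$ gives
\begin{equation}\label{adj}
(\varphi*\zeta_n)(x_0)=\int(\lambda\varphi-L_n\varphi)\mu_n\,dx .
\end{equation}

Take $R>4|x_0|$ and a smooth $f$ with $0\le f\le1$. Let $u_n$ solve $\lambda u_n-L_nu_n=f$ in $B_R$ with zero boundary values, and extend it by zero. Then $0\le u_n\le1/\lambda$, and the $u_n$ are equicontinuous, uniformly in $f$. Let $\chi$ be smooth and convex, vanish in a neighborhood of $(-\infty,0]$, and satisfy $0\le\chi'\le1$. Then $\varphi=\chi(u_n)\in C_0^2$. Since $\chi(s)\le s\chi'(s)$, we have $\lambda\varphi-L_n\varphi\le f$. Letting $\chi(s)\to s^+$ in \eqref{adj}, we obtain
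\begin{equation}\label{oneside}
(u_n*\zeta_n)(x_0)\le\int f\mu_n\,dx .
\end{equation}

We claim that $\mu>0$ almost everywhere. Suppose that $\mu=0$ on a Borel set $A\subset B_{R/4}$. Use \eqref{oneside} with smooth $f=f_n$ converging to $I_A$ almost everywhere. Then $u_n(x_0)\to0$. By the weak Harnack inequality (Theorem 9.22 of \cite{GT}) and equicontinuity, $u_n\to0$ uniformly in $B_{R/2}$. Since $L_nu_n\le\lambda u_n$, Lemma \ref{Lin} shows that the negative part of $D^2u_n$ tends to zero in measure in $B_{R/4}$. Therefore, so does $f_n=\lambda u_n-L_nu_n$, and $|A|=0$. As $R$ is arbitrary, the claim follows. In particular, $a_n\to a$ in $L_{1,\rm loc}$.

Now fix $f$. Any limit point $u$ of $u_n$ belongs to $\cS(B_R,\lambda u-f)$ and vanishes on $\partial B_R$. There is only one such function, call it $u^R_f$. Indeed, by Lemma \ref{reg} the difference $w$ of two of them solves $Lw=\lambda w$, and by Lemma \ref{basic} (c) it has no positive maximum. Thus $u^R_f$ does not depend on $X$. Also, $u^R_f+u^R_{1-f}=u^R_1$, and the maximum principle for $u_n$ gives
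$$
u^R_1(x)\ge\frac1\lambda-\frac{|x|^2+2d/(\delta\lambda)}{\lambda R^2}.
$$
We apply \eqref{oneside} to $f$ and to $1-f$ and use $\int\mu\,dx=1/\lambda$. This yields
$$
u^R_f(x_0)\le\int f\mu\,dx\le u^R_f(x_0)+\lambda^{-1}-u_1^R(x_0).
$$
Letting $R\to\infty$, we see that $\int f\mu\,dx$ does not depend on $X$. Since $f$ and $\lambda$ are arbitrary, the one-dimensional distributions of $X$ are determined by $x_0$. This holds for every $x_0$, which implies weak uniqueness (Section 6.2 of \cite{SV}).
\end{proof}

\section{A stopping time argument}\label{S3}

Here we remove irregular points at which $a$ is almost layered. Nothing is assumed about balls centered outside $\Gamma$, so solutions need not belong to $W^2_p$. In place of the second derivatives we use
$$
E(u,x,r)=r^{-2}\inf_\ell\sup_{B_r(x)}|u-\ell|,
$$
where $\ell$ runs over affine functions. This quantity is subadditive in $u$, and
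\begin{equation}\label{mono}
E(u,x',s)\le(r/s)^2E(u,x,r)\quad\text{if }B_s(x')\subset B_r(x).
\end{equation}
Set $E^*u(x)=\sup_{s\le1/2}E(u,x,s)$. If $w\in\cS(B_2,h)$, we apply Lemma \ref{Lin} to $\pm w_n$, where $w_n$ are the smooth approximations of $w$. Since $E^*w\le\liminf E^*w_n$, Fatou's lemma gives
\begin{equation}\label{weak}
|B_1\cap\{E^*w>1\}|\le N\big(\sup_{B_2}|w|+\|h\|_{L_d(B_2)}\big)^\beta .
\end{equation}

Theorem 1.4 of \cite{Kr09} implies that, for layered $\bar a$ and $p>2$, there are constants $\lambda_0$ and $N$ depending only on $d,\delta,p$ such that $\|h\|_{W^2_p}\le N\|\bar Lh-\lambda_0h\|_{L_p}$ for all $h\in W^2_p(\bR^d)$. By the usual localization, if $h\in C^2(B_3)$ and $\bar Lh=0$, then
\begin{equation}\label{Kry}
\|D^2h\|_{L_{2d}(B_{3-t})}\le N(d,\delta,t)\sup_{B_3}|h|,\qquad 0<t\le1.
\end{equation}

\begin{lemma}\label{level}
For any $\eta>0$ there are $K\ge13$ and $\gamma\in(0,1)$, depending only on $d,\delta,\eta$, with the following property. If $u$ solves $Lu=f$ in $B_4$, $E(u,0,4)\le1$, $|f|\le\gamma$, and $\omega(0,4)\le\gamma$, then
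$$
|B_1\cap\{E^*u>K\}|\le\eta K^{-d}.
$$
\end{lemma}

\begin{proof}
Subtracting an affine function, we may assume that $|u|\le16$. Choose a layered $\bar a$ with smooth $\hat a$ such that $\fint_{B_4}|a-\bar a|\,dx\le2\gamma$. Let $h$ be the classical solution of $\bar Lh=0$ in $B_3$ with $h=u$ on $\partial B_3$. By the interior estimate for $u$ and the global H\"older estimate for $h$ (Corollary 9.29 of \cite{GT}), we have $|u-h|\le Nt^{\sigma}$ on $\partial B_{3-t}$ for some $\sigma=\sigma(d,\delta)>0$.

The function $w=u-h$ solves
$$
Lw=g:=f+(\bar a^{ij}-a^{ij})D_{ij}h .
$$
By \eqref{Kry} and H\"older's inequality, $\|g\|_{L_d(B_{3-t})}\le N(d,\delta,t)\gamma^{1/(2d)}$. Aleksandrov's estimate now gives
$$
\sup_{B_2}|w|+\|g\|_{L_d(B_2)}\le Nt^\sigma+N(d,\delta,t)\gamma^{1/(2d)}.
$$
By \eqref{weak}, the measure of $B_1\cap\{E^*w>1\}$ is as small as we like if first $t$ and then $\gamma$ are small.

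By the Poincar\'e and Sobolev inequalities, $E(h,x,s)^d\le N\fint_{B_s(x)}|D^2h|^d\,dx'$. The maximal function theorem in $L_2$ and \eqref{Kry} then yield
$$
|B_1\cap\{E^*h>K-1\}|\le NK^{-2d}.
$$
Since $E^*u\le E^*h+E^*w$, it remains to choose $K$ and then $\gamma$.
\end{proof}

From now on $K$ and $\gamma$ are the constants corresponding to
$$
\eta=(4\cdot20^dd^{d/2})^{-1}.
$$
If $\bar a$ is layered and $r\le1$, then so is $\bar a_{x,r}$, with $r^{-1}\psi(x+r\,\cdot)$ in place of $\psi$. Hence Lemma \ref{level} can be used in all small balls.

\begin{theorem}\label{layer}
Let $G$ be open and $r_0>0$. If $\omega(x,r)\le\gamma$ for all $x\in\Gamma\cap G$ and $r\le r_0$, then $\Gamma\cap G=\emptyset$.
\end{theorem}

\begin{proof}
Let $B\Subset G$ be a ball, let $f$ be smooth, and let $u_1,u_2\in\cS(B,f)$ agree on $\partial B$. Assuming that $\max(u_1-u_2)>0$, we derive a contradiction in three steps.

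\emph{Step 1}. Set $u=u_1+\tau|x|^2$, $v=u_2$, and $w=u-v$, where $\tau>0$ is so small that $\max_{\bar B}w>\max_{\partial B}w$. Let $\Pi$ be a small closed ball centered at the origin, and let $Z$ be the set of points at which $w(x)-p\cdot x$ attains its maximum over $\bar B$ for some $p\in\Pi$. Then $Z$ is a compact subset of $B$. In $B\setminus\Gamma$ the function $w$ solves $Lw=2\tau\tr a$, so $Z\subset\Gamma$ by Lemma \ref{basic} (c). For a set $Y$, let $p(Y)$ be the set of $p\in\Pi$ for which the maximum is attained in $Y$. We write $|\cdot|$ also for outer measure. Note that $p(Z)=\Pi$.

We consider only those half-open dyadic cubes $C$ that meet $Z$ and have side at most $l_0$. For each of them choose $x_C\in C\cap Z$, and let $r_C$ be the diameter of $C$. The dyadic number $l_0$ is taken so small that always $B_{4r_C}(x_C)\Subset B$ and $4r_C\le r_0\wedge1$. Put
$$
H(C)=E(u,x_C,4r_C)+E(v,x_C,4r_C)+\gamma^{-1}\big(\sup|f|+2\tau d/\delta\big).
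$$
By \eqref{mono}, $H(C)\le4H(C')$ if $C'$ is the parent of $C$.

There is an affine $\ell$ such that $|w-\ell|\le16r_C^2H(C)$ in $B_{4r_C}(x_C)$. If $x\in C$ is a point of maximum for $p$, then $w(x+r_Ce)-w(x)\le r_C\,p\cdot e$ for all unit vectors $e$. It follows that $|p-D\ell|\le32r_CH(C)$. Hence
\begin{equation}\label{slope}
|p(C)|\le NH(C)^d|C|.
\end{equation}

\emph{Step 2}. The \emph{successors} of a cube $P$ are the maximal cubes $C\subset P$ with $H(C)>5KH(P)$. By maximality, they satisfy $H(C)\le20KH(P)$.

Apply Lemma \ref{level} in $B_{4r_P}(x_P)$ to $u/H(P)$ and $v/H(P)$, which is possible because $x_P\in\Gamma\cap G$. We find that all $x\in P$ outside an exceptional set of measure at most $2\eta K^{-d}d^{d/2}|P|$ satisfy
$$
E(u,x,s)+E(v,x,s)\le2KH(P)\quad\text{for all }s\le r_P/2 .
$$
Let $C\subset P$ contain such a point $x$. If $5r_C\le r_P/2$, then the inclusion $B_{4r_C}(x_C)\subset B_{5r_C}(x)$ and \eqref{mono} give $H(C)\le5KH(P)$. Otherwise $r_C\ge r_P/8$, and $H(C)\le64H(P)\le5KH(P)$. Thus all successors of $P$ lie in the exceptional set. By the choice of $\eta$, the sum over the successors satisfies
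\begin{equation}\label{half}
\sum H(C)^d|C|\le\tfrac12H(P)^d|P|.
\end{equation}

Let $\cG_0$ be the finite family of cubes of side $l_0$, and let $\cG_{n+1}$ consist of the successors of the cubes in $\cG_n$. By \eqref{slope} and \eqref{half}, $\sum_{C\in\cG_n}|p(C)|\to0$. Therefore, for some $n$ the set $Y=Z\setminus\bigcup_{C\in\cG_n}C$ satisfies $|p(Y)|>0$. For all cubes $C$ meeting $Y$ we have
$$
H(C)\le(20K)^n\max_{\cG_0}H .
$$
If $Y$ were a null set, we could cover it with such cubes of arbitrarily small total volume, and \eqref{slope} would give $|p(Y)|=0$. Hence $Y$ contains a Lebesgue point $x_0$ of $a$. At this point $E(u,x_0,s)$ and $E(v,x_0,s)$ stay bounded as $s\downarrow0$.

\emph{Step 3}. After subtracting suitable affine functions, $s^{-2}u_{x_0,s}$ and $s^{-2}v_{x_0,s}$ become bounded in $B_1$. By Lemma \ref{basic} (b), (d), along a sequence $s\downarrow0$ they converge locally uniformly to solutions of
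$$
L_0u_0=f(x_0)+2\tau\tr a(x_0),\qquad L_0v_0=f(x_0),
$$
where $L_0=a^{ij}(x_0)D_{ij}$. These solutions are classical, as one sees by subtracting the classical solution of the Dirichlet problem in a smaller ball and using Lemma \ref{basic} (a), (b). Hence $L_0(u_0-v_0)>0$.

On the other hand, $x_0\in Z$. So each rescaled difference is touched from above at the origin by an affine function. The slopes of these functions are bounded, because the differences are bounded in $B_1$. Consequently, $u_0-v_0$ is touched from above at the origin by an affine function, and $L_0(u_0-v_0)(0)\le0$.

This contradiction and Lemma \ref{reg} (a) show that uniqueness holds in every ball $B\Subset G$.
\end{proof}

\section{Auxiliary results on cones}\label{S4}

Write $x=(y,z)$ with $y\in\bR^{d-m}$ and $z\in\bR^m$, where $2\le m\le d$. For $m=d$ the variable $y$ is absent. Put
$$
V=\{z=0\},\qquad C_r=\{|y|<r,\ |z|<r\}.
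$$
Up to and including Theorem \ref{model}, we assume that \emph{$\bar a\in\cA$ depends only on $z$ and all points with $0<|z|<1$ are regular for $\bar a$}. By Lemma \ref{reg}, solutions can be added in that region. Homogeneity of $\bar a$ is not needed yet.

We begin by constructing two barriers. Let $\bar a_n(z)$ be mollifications of $\bar a$. For $j\ge2$ let $\phi_{j,n}(z)$ be the solution of $\bar L_n\phi_{j,n}=0$ in the annulus $1/j<|z|<1$ that equals $0$ on the inner sphere and $1$ on the outer one. Since $\bar L_n|z|\ge0$, we have $|z|-1/j\le\phi_{j,n}\le1$. By the maximum principle, $\phi_{j,n}$ increases with $j$, and its maximum over $1/j\le|z|\le r$ is attained on $|z|=r$.

Along a subsequence of $n$, each $\phi_{j,n}$ converges uniformly in the closed annulus to a function $\phi_j$. The increasing limit $\phi=\lim\phi_j$ solves $\bar L\phi=0$ in $\{0<|z|<1\}$. Fix a unit vector $e\in\bR^m$ and set $q(r)=\phi(re)$. Annuli in $\bR^m$ are connected, so Harnack's inequality applies. For $r\le1/2$ we obtain
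\begin{equation}\label{phi}
\begin{gathered}
|z|\le\phi(z)\le1,\\
\phi(z)\le N_1q(r)\ \text{ if }|z|\le r,\qquad \phi(z)\ge q(r)/N_1\ \text{ if }r/8\le|z|\le r,
\end{gathered}
\end{equation}
where $N_1=N_1(d,\delta)$. It may happen that $\phi\equiv1$.

Next, fix $\rho=\rho(d,\delta)\in(0,1/8]$ such that $4\delta\rho^{-2}-64d/\delta\ge1$. For $r\le1$ and $|y_0|\le r/4$ set
$$
P(x)=r^{-2}\big(\rho^{-2}|z|^2-32|y-y_0|^2\big),
$$
$$
D_j=\{|y-y_0|<r/4,\ 1/j<|z|<\rho r\}.
$$
Then $\bar LP\ge r^{-2}$ and $P\le|z|^2/(\rho r)^2\le1$ in $\bar D_j$. Also, $P\le-1$ on the lateral boundary $|y-y_0|=r/4$, and $P\ge0$ for $y=y_0$. Finally, let
$$
K_r=\{|y|\le r/2,\ \rho r\le|z|\le r/2\}.
$$

The first lemma is a substitute for Hopf's lemma.

\begin{lemma}\label{Hopf}
There is an $N_0=N_0(d,\delta)$ with the following property. Let $r\le1$, let $w\ge0$ solve $\bar Lw=h$ in $C_r\setminus V$, and let $x_1\in K_r$ satisfy $N_0r^2\sup|h|\le w(x_1)$. Then
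$$
w\ge\frac{w(x_1)}{N_0\,q(\rho r)}\,\phi\quad\text{in }C_{\rho r}\setminus V .
$$
\end{lemma}

\begin{proof}
We may assume that $w(x_1)>0$. Since $K_r$ is connected, Harnack's inequality gives $w(x_1)\le N(\min_{K_r}w+r^2\sup|h|)$. Put $c=w(x_1)/(2N)$. If $N_0\ge8N$, then $w\ge c$ on $K_r$ and $|h|\le c/(4r^2)$. Consider
$$
w-\frac c2\Big(\frac{\phi_j}{N_1q(\rho r)}+P\Big)
$$
in $D_j$. This is a solution with right-hand side at most $-c/(4r^2)$, so it attains its minimum on $\partial D_j$. It is nonnegative on the lateral boundary and for $|z|=\rho r$. For $|z|=1/j$ it is at least $-c(j\rho r)^{-2}$. We set $y=y_0$ and let $j\to\infty$. This gives $w\ge c\phi/(2N_1q(\rho r))$ for $|y|\le r/4$ and $0<|z|<\rho r$.
\end{proof}

The next lemma shows that a solution in a full neighborhood of the origin decays faster than $\phi$. The iteration is the one used in Krylov's boundary gradient estimate (Theorem 9.31 of \cite{GT}).

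\begin{lemma}\label{decay}
There is an $\alpha=\alpha(d,\delta)\in(0,1)$ with the following property. Let $R\le1$, and let $W$ solve $\bar LW=h$ in $C_R$, where $|W|\le1$, $|h|\le1$, and $W=0$ on $V$. Then
$$
|W(x)|\le N(d,\delta,R)\,|x|^\alpha\phi(z)\quad\text{in }C_{\rho R}\setminus V .
$$
\end{lemma}

\begin{proof}
Take $P$ and $D_j$ with $r=R$. The functions $4\phi/(\rho R)-2P\pm W$ are solutions in $D_j$ with right-hand sides at most $-1$. They are nonnegative on the lateral boundary and for $|z|=\rho R$. On $|z|=1/j$ they are bounded below by a quantity tending to zero as $j\to\infty$. Taking $y=y_0$, we get $|W|\le4\phi/(\rho R)$ in $C_{\rho R}\setmin V$.

For $r\le\rho R$ let $i(r)$ and $s(r)$ be the infimum and the supremum of $W/\phi$ over $C_r\setminus V$. We claim that
\begin{equation}\label{sign}
i(r)\le0\le s(r).
\end{equation}
If $i(r)>0$, then $W\ge i(r)|z|$ in $C_r$. Hence $W-\Lambda|z|^2$ has a local minimum at the origin for every $\Lambda$, which contradicts Lemma \ref{basic} (c) for large $\Lambda$. The second inequality is symmetric.

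Set $\Delta(r)=s(r)-i(r)$. The functions $W-i(r)\phi$ and $s(r)\phi-W$ are nonnegative solutions in $C_r\setminus V$ with right-hand sides bounded by $1$, and their sum is $\Delta(r)\phi$. So one of them is at least $\Delta(r)q(\rho r)/2$ at the point $x_1=(0,\rho re)$. If $\Delta(r)\ge2N_0r/\rho$, this value is at least $N_0r^2$, because $q(\rho r)\ge\rho r$. In that case Lemma \ref{Hopf} shows that this function is at least $\Delta(r)\phi/(2N_0)$ in $C_{\rho r}\setminus V$. In either case,
$$
\Delta(\rho r)\le\max\big\{(1-(2N_0)^{-1})\Delta(r),\ 2N_0r/\rho\big\}.
$$
Iteration yields $\Delta(r)\le N(d,\delta,R)r^\alpha$. By \eqref{sign}, $|W|\le\Delta(r)\phi$ in $C_r\setminus V$, and the assertion follows.
\end{proof}

\begin{theorem}\label{model}
(a) For $\bar a$, uniqueness holds in every ball $B\Subset\{|z|<1\}$. In particular, all points of $V$ are regular.

(b) If $U$ solves $\bar LU=0$ in $B_1$, then
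$$
\osc_{B_r}U\le Nr^\alpha q(r)\osc_{B_1}U\quad\text{for }r\le\rho/8 .
$$
\end{theorem}

\begin{proof}
(a) Let $f$ be smooth and $u\in\cS(B,f)$. Solve $\bar L_nU_n=f$ in $B$, where $\bar a_n(z)$ are the mollifications of $\bar a$ and the smooth boundary values converge to those of $u$. A subsequence converges to some $U\in\cS(B,f)$. The operator $\bar L_n$ commutes with $D_y$. For a cutoff function $\zeta$ and a large constant $\Lambda$, we apply the maximum principle to $\zeta^2|D_yU_n|^2+\Lambda U_n^2$, and then repeat this for the derivatives in $y$ (Bernstein's method). For $B'\Subset B$ we obtain, uniformly in $n$,
\begin{equation}\label{tan}
\sum_{j\le3}\sup_{B'}|D_y^jU_n|\le N(d,\delta,B',B)\big(\sup_B|U_n|+\|f\|_{C^3(\bar B)}\big).
\end{equation}
Consequently, $g(y):=U(y,0)$ is of class $C^2$ in $B\cap V$.

The function $U$ can be chosen depending only on $f$ and $u|_{\partial B}$, so it suffices to prove that $u=U$. Suppose that $M=\max(u-U)>0$. Then $w=M-u+U\ge0$ solves $\bar Lw=0$ in the connected set $B\setminus V$, and it is positive near $\partial B$. By Harnack's inequality, $w>0$ in $B\setminus V$. Thus $w$ vanishes at a point of $B\cap V$, which we may take to be the origin.

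By Lemma \ref{Hopf}, near the origin and off $V$ we have $w\ge c\phi$ for some $c>0$. By Lemma \ref{decay}, applied to a multiple of $U-g$, we also have $|U-g|\le c\phi/2$ there. Therefore, near the origin,
$$
u=M+U-w\le M+g(y)-c|z|/2,
$$
with equality at the origin. So $u-g+\Lambda|z|^2$ has a local maximum at the origin for every $\Lambda$, contrary to Lemma \ref{basic} (c). Hence $u\le U$, and similarly $u\ge U$.

(b) We may assume that $\osc_{B_1}U=1$ and $|U|\le1$. By (a), in $B_{3/4}$ the function $U$ is a limit of functions $U_n$ as above, with $f=0$. Thus \eqref{tan} gives $|Dg|+|D^2g|\le N$ for $|y|\le1/2$. Lemma \ref{decay} with $R=1/4$ and \eqref{phi} yield $|U-g|\le Nr^\alpha q(r)$ in $B_r$. Also, $\osc_{B_r}g\le Nr$. Finally, Lemma \ref{decay} applied to the linear function $W=e\cdot z$ shows that $r\le Nr^\alpha q(r)$.
\end{proof}

We now perturb the model. Equip $\cA$ with the distance
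$$
\|a-a'\|_*=\int_{\bR^d}e^{-|x|}|a-a'|\,dx .
$$
It makes $\cA$ a separable metric space, in which convergence is the same as convergence in $L_{1,\rm loc}$. The cones form a closed subset. Let $\kappa(x,r)$ be the distance from $a_{x,r}$ to that subset. Denote by $\cK$ the set of proper cones for which all points outside the spine are regular.

The size of a continuous $w\ge0$ will be measured in a way that does not refer to any spine. Namely, let $\nu(w,r)$ be the maximum of $\min_{\bar B}w$ over all balls $B\subset B_{r/4}$ of radius $r/16$.

\begin{lemma}\label{step}
There is a $\theta=\theta(d,\delta)\in(0,1)$ such that for each $\bar a\in\cK$ one can find $\varepsilon=\varepsilon(\bar a)>0$ and $s=s(\bar a)\ge\theta^2$ with the following property. If $\|a-\bar a\|_*\le\varepsilon$ and $\kappa(\xi,1)\le\varepsilon$ for all $\xi\in\Gamma\cap B_1$, then:

(a) any solution of $Lu=f$ in $B_1$ satisfies
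$$
\osc_{B_\theta}u\le s\max\big\{\osc_{B_1}u,\ \varepsilon^{-1}\sup_{B_1}|f|\big\};
$$

(b) any nonnegative $w\in C(B_1)$ solving $Lw=0$ in $B_1\setminus\Gamma$ satisfies
$$
\nu(w,\theta)\ge2s\,\nu(w,1).
$$
\end{lemma}

\begin{proof}
Rotate the coordinates so that the spine of $\bar a$ is $V$. Then the preceding results apply to $\bar a$. Put $s=\theta^{\alpha/2}q(\theta)$. Since $q(\theta)\ge\theta$, we have $s\ge\theta^2$. Choose $\theta\le\rho/8$ so that
$$
N\theta^{\alpha/2}<1,\qquad 2N_0N_1\theta^{\alpha/2}<1,
$$
where $N$ is the constant from Theorem \ref{model} (b). If no $\varepsilon$ is suitable, then there are $a_n\in\cA$, with irregular sets $\Gamma_n$, that satisfy the hypotheses with $\varepsilon=1/n$ and violate (a) or (b).

Suppose that (a) fails infinitely often. After normalization we have solutions $u_n$ with $u_n(0)=0$, $\osc_{B_1}u_n\le1$, $|f_n|\le1/n$, and $\osc_{B_\theta}u_n>s$. A subsequence converges locally uniformly to a solution of $\bar LU=0$ in $B_1$ with $\osc_{B_1}U\le1$ and $\osc_{B_\theta}U\ge s$. This contradicts Theorem \ref{model} (b).

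Suppose that (b) fails infinitely often, with functions $w_n$. We first locate $\Gamma_n$. If $\xi$ is a limit point of a sequence $\xi_n\in\Gamma_n\cap B_1$, then $\bar a(\xi+\cdot)$ is a cone. So $\bar a$ is invariant under dilations about both $0$ and $\xi$. The dilation by $2$ about $0$, followed by the dilation by $1/2$ about $\xi$, is the translation by $\xi/2$. Hence $\xi\in V$. It follows that any compact subset of $B_1\setminus V$ is disjoint from $\Gamma_n$ for large $n$.

Every closed ball of radius $1/16$ in $\bar B_{1/4}$ meets $K_{1/2}$. Hence we can normalize $w_n$ so that $w_n(x_n)=1\ge\nu(w_n,1)$ for some $x_n\in K_{1/2}$. Then $\nu(w_n,\theta)<2s$. By Lemma \ref{basic} (b), (d), a subsequence converges locally uniformly in the connected set $B_1\setminus V$ to a solution $w\ge0$ of $\bar Lw=0$, and $w=1$ at some point of $K_{1/2}$. Since $C_{1/2}\subset B_1$, Lemma \ref{Hopf} gives $w\ge\phi/N_0$ in $C_{\rho/2}\setminus V$.

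On the closed ball of radius $\theta/16$ centered at $(0,3\theta e/16)$ we have $\theta/8\le|z|\le\theta/4$. There, by \eqref{phi}, $w\ge q(\theta)/(N_0N_1)>2s$. So $\nu(w_n,\theta)>2s$ for large $n$, a contradiction.
\end{proof}

In the next theorem the cone is selected anew in each ball.

\begin{theorem}\label{cone}
Let $G$ be open, $r_0>0$, and $\bar a_1,\dots,\bar a_n\in\cK$. Set $\varepsilon_*=\min_j\varepsilon(\bar a_j)$. Suppose that for all $x\in\Gamma\cap G$ and $r\le r_0$ we have
\begin{equation}\label{close}
\min_{j\le n}\big(\|a_{x,r}-\bar a_j\|_*-\varepsilon(\bar a_j)\big)\le0,\qquad\kappa(x,r)\le\varepsilon_* .
\end{equation}
Then $\Gamma\cap G=\emptyset$.
\end{theorem}

\begin{proof}
Let $B\Subset G$ be a ball, let $f$ be smooth, and let $u_1,u_2\in\cS(B,f)$ agree on $\partial B$. Suppose that $M=\max(u_1-u_2)>0$. The function $w=M-u_1+u_2\ge0$ solves $Lw=0$ in $B\setminus\Gamma$. Among its zeros choose one with the largest first coordinate, and move the origin there. Then $w>0$ for $x^1>0$. It follows that $\nu(w,r)>0$ for all small $r$. It also follows that $0\in\Gamma$, since otherwise $w$ would vanish near the origin by Harnack's inequality.

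For small $r$ put
$$
M(r)=\sum_{i=1}^2\max\big\{\osc_{B_r}u_i,\ \varepsilon_*^{-1}r^2\sup|f|\big\}.
$$
Since $w(0)=0$, we have
\begin{equation}\label{nuM}
\nu(w,r)\le\osc_{B_r}w\le M(r).
\end{equation}
By \eqref{close}, Lemma \ref{step} applies to $a_{0,r}$ with some $\bar a_j$, where $j$ depends on $r$. With $s=s(\bar a_j)\ge\theta^2$ we get
$$
M(\theta r)\le sM(r),\qquad\nu(w,\theta r)\ge2s\,\nu(w,r).
$$
Whatever $j$ is, the ratio $M/\nu$ decreases at least by half on passing from $r$ to $\theta r$. Repeating this step, we contradict \eqref{nuM}. Hence $u_1\le u_2$, and by symmetry uniqueness holds in $B$.
\end{proof}

\section{Proof of Theorem \ref{T}}\label{S5}

We take $\gamma$ from Section \ref{S3} and first combine the results obtained so far.

\begin{lemma}\label{Baire}
Let $G$ be open. Suppose that each $x\in G$ outside a countable set satisfies either Assumption \ref{A2} (i) or the following condition:

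(ii$'$) every sequence $r_n\downarrow0$ has a subsequence along which $a_{x,r_n}$ converges to an element of $\cK$.

Then $\Gamma\cap G=\emptyset$.
\end{lemma}

\begin{proof}
Since $\cA$ is separable, there are $\bar a_1,\bar a_2,\ldots\in\cK$ such that the open balls $\{a':\|a'-\bar a_j\|_*<\varepsilon(\bar a_j)\}$ cover $\cK$. For positive integers $l$ and $n$, define
\begin{align*}
F_l&=\{x:\ \omega(x,r)\le\gamma\text{ for all }r\le1/l\},\\
F_{n,l}&=\{x:\ \eqref{close}\text{ holds for }\bar a_1,\dots,\bar a_n\text{ and all }r\le1/l\}.
\end{align*}
These sets are closed, because $\omega(x,r)$, $\kappa(x,r)$, and $a_{x,r}$ depend continuously on $x$.

A point satisfying (i) lies in some $F_l$. Now let $x$ satisfy (ii$'$). There is an $n$ such that, for all $r\le1/n$, the function $a_{x,r}$ lies in one of the first $n$ balls of the covering. Otherwise we would obtain a sequence $a_{x,r_n}$, $r_n\to0$, with no limit point in $\cK$. In addition, $\kappa(x,r)\to0$ as $r\downarrow0$. Hence $x$ lies in some $F_{n,l}$.

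Suppose that $\Gamma\cap G\ne\emptyset$. This set is locally compact, and it is covered by the sets $F_l$, the sets $F_{n,l}$, and countably many singletons. By Baire's theorem, there is a ball $G'\subset G$ such that $\Gamma\cap G'$ is nonempty and is contained in one of these sets. The sets $F_l$ are ruled out by Theorem \ref{layer}, and the sets $F_{n,l}$ by Theorem \ref{cone}. An isolated point of $\Gamma$ is ruled out, after a translation and a dilation, by Theorem \ref{model} (a) with $m=d$. This contradiction completes the proof.
\end{proof}

\begin{lemma}\label{ind}
Every proper tame cone belongs to $\cK$.
\end{lemma}

\begin{proof}
We use induction on the codimension $m\ge2$ of the spine. Let $\bar a$ be a tame cone with spine $V$ of codimension $m$, and let $x\notin V$. Then $T_x\bar a$ is a tame cone whose spine contains $V$. Its spine also contains $x$. Indeed, for $t\in\bR$ and small $r$, homogeneity gives
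$$
\bar a_{x,r}(\xi)=\bar a\big((1+rt)(x+r\xi)\big)=\bar a_{x,r}\big((1+rt)\xi+tx\big)
$$
for almost all $\xi$. Letting $r\downarrow0$, we find that $T_x\bar a=T_x\bar a(\cdot+tx)$.

Thus the spine of $T_x\bar a$ has codimension at most $m-1$. If this codimension is at most one, which is always so for $m=2$, then $\bar a$ satisfies (i) at $x$. Otherwise $T_x\bar a\in\cK$ by the induction hypothesis, and $\bar a$ satisfies (ii$'$) at $x$. By Lemma \ref{Baire} with $G=\bR^d\setminus V$, all points outside $V$ are regular for $\bar a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T}]
By Lemma \ref{ind}, condition (ii) of Assumption \ref{A2} implies (ii$'$). Hence $\Gamma=\emptyset$ by Lemma \ref{Baire}, and weak uniqueness follows from Theorem \ref{prob}.

By Aleksandrov's estimate, it suffices to prove the second assertion for smooth $f$ and $g$. In that case the sequence $u_n$ is precompact in $C(\bar B)$ by Lemma \ref{basic} (e). Its limit points belong to $\cS(B,f)$ and equal $g$ on $\partial B$. By Lemma \ref{reg} (b), there is only one such function.
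\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
In case (b), we have $\omega(x,r)\to0$ at every Lebesgue point $x$, because constant matrices are layered.

In case (a), by Remark \ref{R1} it suffices to show that $a$ is tame. We first check that the indicator of an elementary set $D$ has a tangent at each point $x$, and that this tangent is again the indicator of an elementary set (possibly $\emptyset$ or $\bR^d$). If $D$ is of class $C^1$, the tangent is $0$, $1$, or the indicator of a half space. If $D$ is open and convex and $x\in\bar D$, the sets $(D-x)/r$ increase to an open convex set as $r\downarrow0$, while for $x\notin\bar D$ the tangent is $0$. Finally, let $D=\{g>0\}$ with $g\not\equiv0$ analytic, and let $Q$ be the first nonzero homogeneous term, of degree $k$, in the Taylor expansion of $g$ at $x$. Then $r^{-k}g_{x,r}\to Q$. Since $\{Q=0\}$ is a null set, the tangent is the indicator of $\{Q>0\}$.

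Near any point, $a$ is a finite sum of terms of the form $hI_{D^1}\cdots I_{D^k}$, where $h$ is continuous and the sets $D^j$ are elementary. The tangent of such a term at $x$ is $h(x)\,T_xI_{D^1}\cdots T_xI_{D^k}$, which has the same form. Therefore all iterated tangents of $a$ exist.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} R.F. Bass and E. Pardoux, \emph{Uniqueness for diffusions with piecewise constant coefficients}, Probab. Theory Related Fields 76 (1987), 557--572.

\bibitem{Ca} L.A. Caffarelli, \emph{Interior a priori estimates for solutions of fully nonlinear equations}, Ann. of Math. 130 (1989), 189--213.

\bibitem{CC} L.A. Caffarelli and X. Cabr\'e, ``Fully nonlinear elliptic equations'', Amer. Math. Soc., Providence, RI, 1995.

\bibitem{CEF} M.C. Cerutti, L. Escauriaza, and E.B. Fabes, \emph{Uniqueness for some diffusions with discontinuous coefficients}, Ann. Probab. 19 (1991), 525--537.

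\bibitem{CFL} F. Chiarenza, M. Frasca, and P. Longo, \emph{$W^{2,p}$-solvability of the Dirichlet problem for nondivergence elliptic equations with VMO coefficients}, Trans. Amer. Math. Soc. 336 (1993), 841--853.

\bibitem{Do} H. Dong, \emph{Recent progress in the $L_p$ theory for elliptic and parabolic equations with discontinuous coefficients}, arXiv:2006.03966.

\bibitem{DK} H. Dong and D. Kim, \emph{On the impossibility of $W^2_p$ estimates for elliptic equations with piecewise constant coefficients}, J. Funct. Anal. 267 (2014), 3963--3974.

\bibitem{DKr} H. Dong and N.V. Krylov, \emph{Second-order elliptic and parabolic equations with $B(\bR^2,VMO)$ coefficients}, Trans. Amer. Math. Soc. 362 (2010), 6477--6494.

\bibitem{Ev} L.C. Evans, \emph{Some estimates for nondivergence structure, second order elliptic equations}, Trans. Amer. Math. Soc. 287 (1985), 701--712.

\bibitem{Ga} P. Gao, \emph{The martingale problem for a differential operator with piecewise continuous coefficients}, in: Seminar on Stochastic Processes 1992, Birkh\"auser, Boston, 1993, 135--141.

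\bibitem{GT} D. Gilbarg and N.S. Trudinger, ``Elliptic partial differential equations of second order'', 2nd ed., Springer, Berlin, 1983.

\bibitem{Je} R. Jensen, \emph{Uniformly elliptic PDEs with bounded, measurable coefficients}, J. Fourier Anal. Appl. 2 (1995), 237--259.

\bibitem{KK} D. Kim and N.V. Krylov, \emph{Elliptic differential equations with coefficients measurable with respect to one variable and VMO with respect to the others}, SIAM J. Math. Anal. 39 (2007), 489--506.

\bibitem{Kr80} N.V. Krylov, ``Controlled diffusion processes'', Springer, New York, 1980.

\bibitem{Kr92} N.V. Krylov, \emph{On one-point weak uniqueness for elliptic equations}, Comm. Partial Differential Equations 17 (1992), 1759--1784.

\bibitem{Kr04} N.V. Krylov, \emph{On weak uniqueness for some diffusions with discontinuous coefficients}, Stochastic Process. Appl. 113 (2004), 37--64.

\bibitem{Kr09} N.V. Krylov, \emph{Second-order elliptic equations with variably partially VMO coefficients}, J. Funct. Anal. 257 (2009), 1695--1712.

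\bibitem{Li} F.-H. Lin, \emph{Second derivative $L^p$-estimates for elliptic equations of nondivergent type}, Proc. Amer. Math. Soc. 96 (1986), 447--451.

\bibitem{Na} N. Nadirashvili, \emph{Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 24 (1997), 537--549.

\bibitem{Sa94} M.V. Safonov, \emph{On a weak uniqueness for some elliptic equations}, Comm. Partial Differential Equations 19 (1994), 943--957.

\bibitem{Sa99} M.V. Safonov, \emph{Nonuniqueness for second-order elliptic equations with measurable coefficients}, SIAM J. Math. Anal. 30 (1999), 879--895.

\bibitem{SV} D.W. Stroock and S.R.S. Varadhan, ``Multidimensional diffusion processes'', Springer, Berlin, 1979.

\end{thebibliography}

\end{document}
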